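# A Lusztig character formula for the general linear supergroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the characters of all simple modules of the supergroup $GL(m|n)$ and of its first Frobenius kernel, in every characteristic $p$ above an effectively computable bound that depends only on $m$ and $n$. There is no regularity or typicality assumption. The decomposition numbers are the values at $q=1$ of the coefficients of Kashiwara's global basis in a level-zero tensor module of $U_q(\widehat{\mathfrak{sl}}_p)$.

## 1. Introduction

### 1.1. Previous results

Marko and Zubkov [MZ1] studied the center of $\mathrm{Dist}(GL(m|n))$ in characteristic $p$ and compared central characters with blocks for $GL(1|1)$. Central characters and blocks restrict which simple modules can occur in a standard module. The underlying problem is to find the multiplicities, or equivalently the irreducible characters. The following is known.

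* In characteristic zero, Serganova [Se] and Brundan [B] solved the problem. Brundan's conjecture for category $\mathcal O$ was proved in [CLW] and [BLW].
* For $GL_m$ and $p\gg0$, the answer is Lusztig's formula, whose proof was completed by Andersen, Jantzen and Soergel [AJS]. Fiebig [F] gave an explicit bound on $p$. Williamson [W] showed that any such bound grows at least exponentially in $m$. Riche and Williamson [RW] gave formulas in terms of $p$-Kazhdan–Lusztig polynomials.
* For $mn\ne0$ and $p>0$, Kujawa found a crystal structure and a Steinberg tensor product theorem [Ku1, Ku2]. Linkage and blocks are treated in [MZ2], and a Jantzen sum formula in [PS]. *Typical* blocks reduce to the even subgroup, by Zhao [Zh] and Shibata [Sh].

Polynomial representations are also related to symmetric groups [D, BKu]. That relation involves partitions whose length grows with $p$, so the large-$p$ theorem for a fixed $GL_N$ does not apply. To my knowledge, no Lusztig-type formula was known for general atypical weights. We prove one for all weights.

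### 1.2. Notation

Let $\mathbb F$ be algebraically closed of characteristic $p\ge3$. Let $m\ge1$, $n\ge0$, $r=m+n$ and $G=GL(m|n)$. Let $T$ be the diagonal torus and $X=\bigoplus_{i=1}^r\mathbb Z\varepsilon_i$ its character group, with the dominance order. Write $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$ for the Lie superalgebra and $e_{ij}$ for the matrix units. Put $\sigma_i=1$ for $i\le m$ and $\sigma_i=-1$ for $i>m$.

Let $\mathcal C$ be the category of finite-dimensional $X$-graded modules over $u(\mathfrak g)=\mathrm{Dist}(G_1)$ in which $e_{ij}$ has degree $\varepsilon_i-\varepsilon_j$ and $e_{ii}$ acts in degree $\mu$ by $\mu_i$. Up to parity shifts, which we ignore, these are the $G_1T$-supermodules. The baby Verma module $Z(\mu)$ has character
$$\operatorname{ch}Z(\mu)=e^\mu\prod_{\alpha>0\text{ even}}\frac{1-e^{-p\alpha}}{1-e^{-\alpha}}\prod_{\alpha>0\text{ odd}}(1+e^{-\alpha}).$$
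Let $L(\mu)$ be its simple head and $P(\mu)$ the projective cover of $L(\mu)$. Let $Q(\lambda)$ be the indecomposable projective with *highest* weight $\lambda$ (see Lemma 4.1).

Regard $\lambda\in X$ as a configuration of $r$ particles on the circle $\mathbb Z/p$. Particle $i$ sits at the residue of
$$a_i(\lambda)=\lambda_i-i+1\quad(i\le m),\qquad a_i(\lambda)=-\lambda_i+i-2m\quad(i>m).$$
The edge joining $c$ and $c+1$ has *colour* $c$. Adding $\varepsilon_i$ to $\lambda$ moves particle $i$ by $\sigma_i$, across the edge whose colour is the residue of
$$\chi_i(\lambda)=\sigma_i\lambda_i-\sum_{j<i}\sigma_j .$$
Define the *sign* $\eta_c(\lambda,i)$ to be $+1$ if $\chi_i(\lambda)\equiv c$, to be $-1$ if $\chi_i(\lambda)-\sigma_i\equiv c$, and to be $0$ otherwise.

The algebra $U_q=U_q(\widehat{\mathfrak{sl}}_p)$ acts on $\mathbb T=\bigoplus_{\lambda\in X}\mathbb Q(q)v_\lambda$ by $K_cv_\lambda=q^{\sum_j\eta_c(\lambda,j)}v_\lambda$ and
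$$F_cv_\lambda=\sum_{\eta_c(\lambda,i)=1}q^{\sum_{j<i}\eta_c(\lambda,j)}v_{\lambda+\varepsilon_i},\qquad 
E_cv_\lambda=\sum_{\eta_c(\lambda,i)=-1}q^{-\sum_{j>i}\eta_c(\lambda,j)}v_{\lambda-\varepsilon_i}.$$
This is the tensor product $V(\varpi_1)^{\otimes m}\otimes V(\varpi_{p-1})^{\otimes n}$ of level-zero fundamental modules. The operators $z^\nu:v_\lambda\mapsto v_{\lambda+p\nu}$, $\nu\in X$, commute with the action.

Define $\kappa\in X$ by $a_i(\kappa)=1$ for $i\le m$ and $a_i(\kappa)=0$ for $i>m$. Let $\mathbb M$ be the $\mathbb Q[q^{\pm1}]$-module generated from $v_\kappa$ by the $z^\nu$ and the divided powers of the $E_c$ and $F_c$. By Kashiwara [K2, §8] (see also [N]), $\mathbb M$ has an antilinear bar involution that fixes $v_\kappa$ and commutes with these operators. It also has a unique basis of bar-invariant vectors
$$B_\lambda=\sum_\mu d_{\mu\lambda}(q)\,v_\mu,\qquad d_{\mu\lambda}\in\delta_{\mu\lambda}+q\,\mathbb Q[q]\qquad(\lambda\in X).$$
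These sums are finite, and $z^\nu B_\lambda=B_{\lambda+p\nu}$.

### 1.3. Results

**Theorem A.** *There is an effectively computable number $p_0(m,n)$ such that, for all $p>p_0(m,n)$ and all $\lambda\in X$,*
$$\operatorname{ch}Q(\lambda)=\sum_\mu d_{\mu\lambda}(1)\operatorname{ch}Z(\mu).$$

**Corollary B.** *Let $p>p_0(m,n)$. For each $\lambda\in X$ there is a unique $\hat\lambda$ such that $\lambda$ is the least element of $\{\mu:d_{\mu\hat\lambda}(1)\neq0\}$, and*
$$[Z(\mu):L(\lambda)]=d_{\mu\hat\lambda}(1)\qquad\text{for all }\mu\in X.$$
*Inverting this unitriangular matrix gives every $\operatorname{ch}L(\lambda)$. After increasing $p_0$ to cover $GL_m$ and $GL_n$, the Steinberg tensor product theorem gives the character of every simple $GL(m|n)$-supermodule.*

The bound produced by the proof is very large, and we do not optimize it.

**Example.** Take $GL(2|1)$ and $p\geq5$, and label weights by $(a_1,a_2|a_3)$. A translate of the bar-invariant vector
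$$F_2F_3\cdots F_{p-1}F_0^{(2)}F_{p-1}\cdots F_3F_2E_0F_1^{(2)}v_\kappa$$
equals
$$v_{(1,3|3)}+q\,v_{(1,2|2)}+q\,v_{(3-p,\,p+1|3)}+q^2v_{(2-p,\,p+1|2)}.$$
This vector is therefore $B_{(1,3|3)}$. For large $p$, the module $L(2-p,p+1|2)$ occurs once in each of these four baby Verma modules and in no other.

**Outline.** We build projective modules by translating the Steinberg supermodule. We show that their decomposition is given by the ranks modulo $p$ of certain Gram matrices for quiver Hecke algebras (§§3–4). Over $\mathbb Q$, those ranks are controlled by canonical bases. The difficulty is that the quiver has $p$ vertices and the number of strands also grows with $p$, so there is no fixed algebra to reduce modulo large primes. We overcome this by showing that the Gram matrices we need belong to a *finite set independent of $p$* (§§2 and 5).

The use of a deformed highest weight follows [AJS]. The Hecke algebra action on singular vectors follows Arakawa and Suzuki [AS].

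## 2. The tensor module

For a word $\mathbf c=(c_1,\dots,c_d)$ of colours, put $F_{\mathbf c}=F_{c_d}\cdots F_{c_1}$. A *run* is a word $(c,c+1,c+2,\dots)$ or $(c,c-1,c-2,\dots)$ of length at most $p-1$. A *$K$-word* is a concatenation of at most $K$ runs.

Let $\mathbf B$ be the canonical basis of $U_q^-$, and let $\mathbf B_d$ be its part of degree $d$. We use the following known result.

**(KN)** *The nonzero vectors $bv_\kappa$, $b\in\mathbf B$, are linearly independent. Each is a $\mathbb Z$-linear combination of the $B_\mu$. If $v_\lambda$ is obtained from $v_\kappa$ in the crystal of $\mathbb T$ by $d$ operators $\tilde f_c$, then $B_\lambda=bv_\kappa$ for some $b\in\mathbf B_d$.*

To deduce this from the literature, let $\varpi=m\varpi_1+n\varpi_{p-1}$, and let $V(\varpi)$ be the extremal weight module with generator $u_\varpi$. By [K1], the nonzero vectors $bu_\varpi$ are distinct global basis vectors. Their labels are the elements of the crystal of $V(\varpi)$ that lie in $B(\infty)\otimes t_\varpi\otimes u_{-\infty}$. This set, together with $0$, is stable under the $\tilde f_c$.

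By [N, Theorem 1], the map $V(\varpi)\to\mathbb T$ sending $u_\varpi$ to $v_\kappa$ is injective and preserves crystal lattices. It sends each global basis vector to some $B_\mu$ multiplied by a product of Schur polynomials in the shift operators. This gives (KN).

At $q=1$, the $F_c$ generate the Lie algebra
$$\mathfrak f=\{\text{strictly lower triangular matrices}\}\oplus\zeta\,\mathfrak{sl}_p(\mathbb Q)[\zeta].$$
The space $\mathbb T_1=\bigoplus\mathbb Qv_\lambda$ is a tensor product of loop modules of the natural representation and its dual. On the $i$th factor, $\zeta$ acts as $\pm z^{\varepsilon_i}$.

**Lemma 2.1.** *The vectors $B_\mu|_{q=1}$ are linearly independent. The kernel of $U(\mathfrak f)\to\mathbb T_1$, $h\mapsto hv_\kappa$, is spanned by the specializations of those $b\in\mathbf B$ for which $bv_\kappa=0$ in $\mathbb T$.*

*Proof.* The space $\mathbb T_1$ is free of rank $p^r$ over the ring of Laurent polynomials in the $z^{\varepsilon_i}$. Let $\mu$ run over representatives of $X/pX$. By (KN), these $p^r$ vectors $B_\mu|_{q=1}$ generate a submodule containing $U(\mathfrak f)v_\kappa$.

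Specialize the $r$ loop variables to distinct nonzero numbers. By interpolation, $\mathfrak f$ maps onto $\mathfrak{sl}_p^{\oplus r}$. The resulting $p^r$-dimensional module is therefore simple, and so it is generated by $v_\kappa$. Hence the determinant of our $p^r$ vectors is nonzero. This proves the first claim. The second follows from the first and (KN). ∎

**Lemma 2.2.** *Put $C=r(r+3)$. For each $\lambda\in X$ there are $\nu\in X$, $d\le Cp$ and $b\in\mathbf B_d$ with $B_{\lambda+p\nu}=bv_\kappa$.*

*Proof.* By (KN), it suffices to take $\lambda$ into $\kappa+pX$ using at most $Cp$ operators $\tilde e_c$.

Call an application of some $\tilde e_c^{\max}$ a *move*. It uses at most $r$ operators. By the tensor product rule, it moves only particles of sign $-1$, each one step backwards. It always moves such a particle if no particle of smaller index has sign $+1$. A move has *type I* if $c\equiv a_1-1$, and *type II* if $c\equiv a_{m+1}$. All positions below are taken modulo $p$.

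Suppose that particles $1,\dots,j$ share a position, where $j\le m$. A type I move takes all of them one step backwards. If $j<m$ and particle $j+1$ is elsewhere, it stays put. So at most $mp$ moves gather particles $1,\dots,m$ at one position. If particle $m+1$ is also there, one more type I move separates it from them.

Now use type II moves. Particles $1,\dots,m$ do not have sign $+1$ for such a move. They stay together and stay apart from particle $m+1$: they either do not move or exchange positions with it. As before, at most $np$ moves gather particles $m+1,\dots,r$.

Type I moves now keep each group together and keep the two groups apart. At most $p$ of them bring the first group to position $1$. Then at most $p$ type II moves raise the position of the second group to $p\equiv0$, without disturbing the first group. If $n=0$, omit the steps involving the second group. In total we used at most $(r+3)p$ moves. ∎

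**Lemma 2.3.** *There is a number $K$, depending only on $r$, with the following property. For $d\le Cp$, the space $U(\mathfrak f)_dv_\kappa$ is spanned by the vectors $F_{\mathbf c}v_\kappa$ with $\mathbf c$ a $K$-word of length $d$.*

*Proof.* Here "bounded" means bounded in terms of $r$. The real root vectors of $\mathfrak f$ are the elements $Y_{a',a}$, for integers $a<a'$ with $a\not\equiv a'$, taken up to a common shift by $p$. The element $Y_{a',a}$ has degree $a'-a$ and moves a particle of the natural loop module from $a$ to $a'$. The imaginary root spaces have degrees $kp$, $k\ge1$.

*Step 1: boundedly many root vectors suffice.* Call $Y_{a',a}$ *active* if $a\equiv1$ or $a'\equiv0$. The other real root vectors kill $v_\kappa$. Use a PBW basis with the active vectors on the left, the imaginary ones in the middle, and the remaining ones on the right.

Consider the diagonal matrix with entry $1$ in position $1$, entry $-1$ in position $0$, and zeros elsewhere. Its eigenvalues on $\mathbb T_1$ are integers in $[-r,r]$, and each active vector strictly lowers them. So a PBW monomial of degree $d$ that does not kill $v_\kappa$ has at most $2r$ active factors, at most $C$ imaginary factors, and no others.

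*Step 2: short root vectors suffice.* Call $Y_{a',a}$ *short* if $a'-a<p$. If $a'-a>p$, choose $a''\in\{a'-p+1,\,a'-p+2\}$ with $a''\not\equiv a$. Then $Y_{a',a}=[Y_{a',a''},Y_{a'',a}]$. The imaginary root space of degree $kp$ is spanned by the brackets $[F_c,Y_{c+kp,\,c+1}]$. Since $p-2\ge p/3$, it follows that $U(\mathfrak f)_dv_\kappa$ is spanned by products of boundedly many short root vectors applied to $v_\kappa$.

*Step 3: expanding a short root vector.* A short $Y_{a',a}$ is an iterated bracket of $F_a,\dots,F_{a'-1}$. It is therefore a combination of monomials $F_{\mathbf c}$ in which each of these colours occurs exactly once. These colours form a path in the Dynkin diagram. Orient each edge of this path from the colour used earlier to the colour used later. The orientation determines $F_{\mathbf c}$, because nonadjacent generators commute.

Consecutive steps of one particle have adjacent colours. So the step at a source of the orientation must be made by a particle that has not yet moved in $\mathbf c$. Thus $F_{\mathbf c}$ acts as zero on $\mathbb T_1$ if there are more than $r$ sources.

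Otherwise, list first the sources, then the interiors of the maximal directed subpaths, and then the sinks. This word gives the same monomial and has at most $r+2r+(r+1)$ runs. Combining the three steps proves the lemma. ∎

## 3. Gram matrices for quiver Hecke algebras

### 3.1. The algebra

Write $c\cdot c'$ for the Cartan matrix entry of $\widehat{\mathfrak{sl}}_p$. Let $R=R_d$ be the quiver Hecke algebra over $\mathbb Z$ of the cyclic quiver $\mathbb Z/p$. It is defined by the relations in the Main Theorem of [BK], without the cyclotomic relation.

Its generators are orthogonal idempotents $1_{\mathbf c}$ for the words of length $d$, commuting elements $y_1,\dots,y_d$, and elements $\psi_1,\dots,\psi_{d-1}$. It is graded by $\deg y_k=2$ and $\deg\psi_k1_{\mathbf c}=-c_k\cdot c_{k+1}$. Let $s_k=(k,k+1)$ and $\delta=\delta_{c_k,c_{k+1}}$. Among the relations are
$$\psi_k1_{\mathbf c}=1_{s_k\mathbf c}\psi_k,\qquad (y_{k+1}\psi_k-\psi_ky_k)1_{\mathbf c}=(\psi_ky_{k+1}-y_k\psi_k)1_{\mathbf c}=\delta1_{\mathbf c}.$$
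The element $\psi_k^21_{\mathbf c}$ is $0$, $\pm(y_k-y_{k+1})1_{\mathbf c}$ or $1_{\mathbf c}$, according as $c_k\cdot c_{k+1}$ is $2$, $-1$ or $0$. The braid relation has a correction term only when $c_k=c_{k+2}$.

The algebra has an anti-involution $*$ fixing the generators. It has a basis consisting of the elements $\psi_wy_1^{n_1}\cdots y_d^{n_d}1_{\mathbf c}$, for any choice of reduced expressions of the permutations $w$ [KL, R]. We use two further theorems.

**(VV)** [VV, R] *The simple graded $R\otimes\mathbb Q$-modules are the grading shifts of finite-dimensional self-dual modules $L_b$, $b\in\mathbf B_d$. They satisfy $F_{\mathbf c}=\sum_b\dim_q(1_{\mathbf c}L_b)\,b$.*

**(BK)** [BK, §3] *Let $H_d$ be the degenerate affine Hecke algebra over $\mathbb F$, with generators $x_k$ and $s_k$. Every $H_d$-module killed by a power of $x_1^p-x_1$ is functorially an $R\otimes\mathbb F$-module, and the two algebras have the same image. The idempotent $1_{\mathbf c}$ projects onto the generalized $\mathbf c$-eigenspace of $(x_1,\dots,x_d)$, and $y_k1_{\mathbf c}=(x_k-c_k)1_{\mathbf c}$. Moreover $\psi_k1_{\mathbf c}=(s_k+f)f'1_{\mathbf c}$ for fixed power series $f,f'$ in $y_k,y_{k+1}$, depending on $k$ and $\mathbf c$.*

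### 3.2. Paths

A *path* is a sequence $\tau\in\{1,\dots,r\}^d$ of *labels*. It visits the weights $\tau[k]=\kappa+\varepsilon_{\tau_1}+\dots+\varepsilon_{\tau_k}$. Its word $\mathbf c(\tau)$ has letters $c_k\equiv\chi_{\tau_k}(\tau[k-1])$. For $j<i$ put
$$\deg_{ij}\tau=\deg_{ji}\tau=\sum_{k:\,\tau_k=i}\eta_{c_k}(\tau[k-1],j),\qquad \deg\tau=\sum_{j<i}\deg_{ij}\tau .$$
The definition of the action gives
$$F_{\mathbf c}v_\kappa=\sum_{\mathbf c(\tau)=\mathbf c}q^{\deg\tau}v_{\tau[d]}.\tag{1}$$
A step of colour $c'$ changes the sign $\eta_c$ of the moving particle by $-c\cdot c'$. So if $\tau_k=i>j=\tau_{k+1}$, then
$$\deg_{ij}(s_k\tau)=\deg_{ij}\tau-c_k\cdot c_{k+1},\tag{2}$$
and the degrees for all other pairs of labels are unchanged.

### 3.3. The modules

Let $\mu=\kappa+\sum\ell_i\varepsilon_i$ with $\ell_i\ge0$ and $\sum\ell_i=d$. Let $\tau^0=(r^{\ell_r},\dots,1^{\ell_1})$ be the weakly decreasing path to $\mu$, and put $\mathbf c^0=\mathbf c(\tau^0)$. Let $S=\mathbb Z[t_1,\dots,t_r]$ with $\deg t_i=2$. Let $S'$ be obtained from $S$ by inverting all $t_i-t_j$, $i\neq j$.

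The parabolic subalgebra $R_{\ell_r}\otimes\dots\otimes R_{\ell_1}$ acts on a free rank-one module $Sg$ by
$$1_{\mathbf c^0}g=g,\qquad y_kg=t_{\tau^0_k}\,g,\qquad \psi_kg=0\quad\text{if }\tau^0_k=\tau^0_{k+1}.\tag{3}$$
The relations hold because consecutive colours of one particle are adjacent, and any three consecutive ones are distinct.

Let $M(\mu)$ be the induced $R\otimes S$-module, graded by $\deg g=\deg\tau^0$. For a path $\tau$ to $\mu$, let $w_\tau$ be the shortest permutation taking $\tau^0$ to $\tau$, and put $\psi_\tau=\psi_{w_\tau}$. We choose the reduced expressions in §5. The vectors $\psi_\tau g$ form an $S$-basis of $M(\mu)$. The vector $\psi_\tau g$ has word $\mathbf c(\tau)$, and by (2) it has degree $\deg\tau$.

The next lemma is a version of Young's seminormal form.

**Lemma 3.1.** *The module $M(\mu)\otimes_SS'$ has a basis $(g_\tau)$ such that $g_{\tau^0}=g$, $1_{\mathbf c(\tau)}g_\tau=g_\tau$ and $y_kg_\tau=t_{\tau_k}g_\tau$. Put $i=\tau_k$ and $j=\tau_{k+1}$. If $i=j$, then $\psi_kg_\tau=0$. Otherwise*
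$$\psi_kg_\tau=\beta\,g_{s_k\tau}-\frac{\delta_{c_k,c_{k+1}}}{t_i-t_j}\,g_\tau,\qquad
\beta=\begin{cases}1&i>j,\\ \pm(t_i-t_j)^{-c_k\cdot c_{k+1}}&i<j.\end{cases}\tag{4}$$

*Proof.* Order the basis $\psi_\tau g$ by the length of $w_\tau$. Then $y_k$ is triangular, with diagonal entries $t_{\tau_k}$. These joint eigenvalues distinguish the paths. So over the fraction field there is a unique joint eigenvector $g_\tau$ equal to $\psi_\tau g$ plus shorter terms. It has word $\mathbf c(\tau)$.

If $i=j$, then $\psi_kg_\tau$ has the same eigenvalues as $g_\tau$ but a different word, so it is zero.

If $i\ne j$, the relations show that $(\psi_k+\delta/(t_i-t_j))g_\tau$ has the eigenvalues of $g_{s_k\tau}$. It therefore equals $\beta g_{s_k\tau}$ for some scalar $\beta$. For $i>j$, comparing leading terms gives $\beta=1$. For $i<j$, apply $\psi_k$ to the formula for $s_k\tau$ and use the relation for $\psi_k^2$.

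Finally, (4) and induction on length show that the unitriangular change of basis is defined over $S'$. ∎

Define
$$\gamma=\prod_{j<i}(t_i-t_j)^{\deg_{ij}\tau^0},\qquad \phi\Big(\sum_\tau f_\tau g_\tau\Big)=\gamma f_{\tau^0}.$$
By Lemma 3.1, the map $v\mapsto\phi(v)g$ is a homomorphism for the parabolic subalgebra. So the formula
$$\langle hg,v\rangle=\phi(h^*v)\qquad(h\in R\otimes S)$$
defines an $S'$-valued pairing on $M(\mu)$. It satisfies $\langle hv,v'\rangle=\langle v,h^*v'\rangle$. It is homogeneous of degree zero, because $\deg\gamma=2\deg g$. Define the Gram matrix
$$\Gamma(\mathbf c,\mu)=\big(\langle\psi_\tau g,\psi_{\tau'}g\rangle\big)_{\tau,\tau'},$$
where $\tau$ and $\tau'$ run over the paths to $\mu$ with word $\mathbf c$.

Since $\phi(v)=\langle g,1_{\mathbf c^0}v\rangle$, we have the following criterion:
$$\text{if }\Gamma(\mathbf c^0,\mu)\text{ has entries in }S,\text{ then the whole pairing on }M(\mu)\text{ is }S\text{-valued.}\tag{5}$$

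## 4. Gram matrices and projective modules

Everything in this section holds for all odd $p$. A vector is *singular* if $\mathfrak n^+$ kills it.

### 4.1. Projective modules

The map $e_{ij}\mapsto e_{ji}$ is an anti-automorphism of the ordinary associative algebras $U(\mathfrak g)$ and $u(\mathfrak g)$. It defines a duality $N\mapsto N^\vee$ on $\mathcal C$ that preserves characters. Since $u(\mathfrak g)$ is a Frobenius algebra, projectives and injectives in $\mathcal C$ coincide. They are free over $u(\mathfrak n^-)$.

For projective $N$ put
$$[N]=\sum_\mu\dim(N/\mathfrak n^-N)_\mu\;v_\mu\in\mathbb T_1.$$
By freeness, the coefficient of $v_\mu$ is the coefficient of $\operatorname{ch}Z(\mu)$ in $\operatorname{ch}N$. Since $\operatorname{Hom}(N,Z(\mu)^\vee)=(N/\mathfrak n^-N)_\mu^*$, we also have
$$[P(\lambda)]=\sum_\mu[Z(\mu):L(\lambda)]\,v_\mu.\tag{6}$$

**Lemma 4.1.** *(a) For each $\mu$ there is a unique indecomposable projective $Q(\mu)$ whose weights are all $\le\mu$ and whose $\mu$-weight space is a line. Every indecomposable projective has this form. The multiplicity of $Q(\mu)$ in a projective $N$ is the rank of the natural map $N_\mu^{\mathfrak n^+}\to(N/\mathfrak n^-N)_\mu$.*

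*(b) The module $Z(\kappa)$ is simple and projective.*

*Proof.* (a) The projective module $u(\mathfrak g)\otimes_{u(\mathfrak h)}\mathbb F_\nu$ has a greatest weight, of multiplicity one. Choose $\nu$ so that this weight is $\mu$, and let $Q(\mu)$ be the indecomposable summand containing it. Freeness over $u(\mathfrak n^-)$ gives an embedding $Z(\mu)\hookrightarrow Q(\mu)$. Applying the same argument to the dual gives a surjection $Q(\mu)\twoheadrightarrow Z(\mu)^\vee$.

Let $N$ be an indecomposable projective for which the stated rank is nonzero. Then some composite $Z(\mu)\to N\to Z(\mu)^\vee$ is nonzero in weight $\mu$. Since $N$ is injective and projective, we obtain a composite $Q(\mu)\to N\to Q(\mu)$ that is nonzero in weight $\mu$. This endomorphism is not nilpotent, so it is invertible. Hence $N\cong Q(\mu)$, and the rank is $1$. The rank is nonzero whenever $\mu$ is a maximal weight of $N$, and it is additive in $N$. This proves (a).

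(b) This is a Steinberg supermodule (see [Zu, Sh]). We recall the argument. Reverse the order of $1,\dots,r$ by adjacent transpositions. When interchanging $i,j$, with $i$ first, replace the current highest weight vector $v$ by $e_{ji}^{p-1}v$ if $\sigma_i=\sigma_j$, and by $e_{ji}v$ otherwise. The new vector is a highest weight vector for the new order, and its $\rho$-shifted weight is unchanged modulo $p$.

By the choice of $\kappa$, the weight $\nu$ of $v$ satisfies $\nu_i-\nu_j\equiv-1$ in the first case and $\nu_i+\nu_j\not\equiv0$ in the second. So the new vector generates the old one. We end with a generator of $Z(\kappa)$ killed by $\mathfrak n^-$. It spans the one-dimensional $u(\mathfrak n^-)$-socle, so $Z(\kappa)$ is simple.

The composite $Z(\kappa)\to Q(\kappa)\to Z(\kappa)^\vee$ is then an isomorphism. Thus $Z(\kappa)$ is projective. ∎

**Proposition 4.2.** *Modulo $p$, the entries of every $\Gamma(\mathbf c,\mu)$ lie in $\mathbb F_p[t_1,\dots,t_r]$. Let $\operatorname{rk}_p(\mathbf c,\mu)$ be the rank of the reduced matrix at $t=0$. Then*
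$$F_{\mathbf c}v_\kappa\big|_{q=1}=\sum_\mu\operatorname{rk}_p(\mathbf c,\mu)\,[Q(\mu)].$$

The proof occupies the rest of this section.

### 4.2. Deformation

Let $A=\mathbb F[[t_1,\dots,t_r]]$, with maximal ideal $\mathfrak m$ and fraction field $\mathbb K$. Let $Z_A$ be the deformed baby Verma module. It is free over $u(\mathfrak n^-)\otimes A$ on an even singular vector $v_0$ of degree $\kappa$, with $e_{ii}v_0=(\kappa_i+\sigma_it_i)v_0$. We continue to call the $X$-degree the weight.

Let $V$ be the natural supermodule, with basis $w_1,\dots,w_r$. Put
$$N_A=Z_A\otimes V^{\otimes d},\qquad N=N_A/\mathfrak mN_A.$$
By Lemma 4.1(b), $N$ is projective.

Give $Z_A$ the symmetric contravariant form with $(v_0,v_0)=1$, and make the $w_i$ orthonormal. The product form on $N_A$, taken without signs, is contravariant. It is perfect because $Z(\kappa)$ is simple.

The tensor $\Omega=\sum_{i,j}\sigma_j\,e_{ij}\otimes e_{ji}$ commutes with $\mathfrak g$ and is self-adjoint. On $V\otimes V$ it acts as the super flip. Let $x_k$ act on $N_A$ as $\Omega$ between $Z_A\otimes V^{\otimes(k-1)}$ and the $k$th copy of $V$. Let $s_k$ act as the super flip of copies $k$ and $k+1$. This is the usual action of $H_d$, and its generators are self-adjoint.

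Let $\Sigma_A(\mu)$ be the module of singular vectors of weight $\mu$ in $N_A$. Let $\pi:N_A\to A\otimes V^{\otimes d}$ take the coefficient of $v_0$. We have
$$N_A=(Av_0\otimes V^{\otimes d})\oplus\mathfrak n^-N_A,$$
and the singular vectors form the orthogonal complement of $\mathfrak n^-N_A$. Therefore
$$\pi:\Sigma_A(\mu)\xrightarrow{\ \sim\ }A\otimes(V^{\otimes d})_{\mu-\kappa}.\tag{7}$$
This isomorphism commutes with the $s_k$. The same statement holds over $\mathbb K$ and over $\mathbb F$. In particular, $\Sigma_A(\mu)$ reduces modulo $\mathfrak m$ to $N_\mu^{\mathfrak n^+}$. The form identifies $(N/\mathfrak n^-N)_\mu$ with the dual of this space.

**Lemma 4.3.** *Let $v\in Z_A\otimes V^{\otimes k}\otimes_A\mathbb K$ be singular of weight $\nu$, with $(v,v)\neq0$. Put $\theta_j=\chi_j(\nu)+t_j$. Then $\prod_{j\le i}(\Omega-\theta_j)$ kills $v\otimes w_i$. There is a singular vector*
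$$v'=v\otimes w_i+\sum_{j<i}u_jv\otimes w_j,\qquad u_j\in U(\mathfrak n^-)_{\varepsilon_i-\varepsilon_j}\otimes\mathbb K,$$
*such that $\Omega v'=\theta_iv'$ and*
$$(v',v')=(v,v)\prod_{j<i}\frac{\theta_i-\theta_j}{\theta_i-\theta_j+\sigma_j}.\tag{8}$$

*Proof.* Put $\epsilon_{ij}=(-1)^{|e_{ij}||v|}$. Direct calculation gives
$$(\Omega-\theta_i)(v\otimes w_i)=\sum_{j<i}\sigma_j\epsilon_{ij}\,e_{ij}(v\otimes w_j),\qquad
e_{jl}(v\otimes w_i)=\delta_{li}\,\epsilon_{ij}\,v\otimes w_j\quad(j<l).\tag{9}$$
The first assertion follows by induction on $i$. The $\theta_j$ are distinct, so
$$v''=\prod_{j<i}\frac{\Omega-\theta_j}{\theta_i-\theta_j}\,(v\otimes w_i)$$
is the component of $v\otimes w_i$ in the $\theta_i$-eigenspace of $\Omega$. By the second formula in (9), it is singular.

For an indeterminate $\xi$ put
$$G_i=\big((\xi-\Omega)^{-1}(v\otimes w_i),\,v\otimes w_i\big)/(v,v).$$
By (9) and contravariance, $(\xi-\theta_i)G_i=1+\sum_{j<i}\sigma_jG_j$. Solving this recursion gives
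$$G_i=\frac1{\xi-\theta_i}\prod_{j<i}\frac{\xi-\theta_j+\sigma_j}{\xi-\theta_j}.$$
Let $\varrho\neq0$ be its residue at $\theta_i$. Eigenspaces of $\Omega$ are orthogonal, so
$$(v'',v'')=(v'',v\otimes w_i)=\varrho\,(v,v).$$
The vector $v''$ lies in $U(\mathfrak n^-)v\otimes V$ over $\mathbb K$, and the last equation shows that its coefficient of $v\otimes w_i$ is $\varrho$. Take $v'=v''/\varrho$. ∎

### 4.3. Proof of Proposition 4.2

*Step 1: a generator.* Starting from $v_0$, apply Lemma 4.3 along the path $\tau^0$. We obtain a singular vector $\tilde g$ of weight $\mu$ with
$$x_k\tilde g=(c^0_k+t_{\tau^0_k})\,\tilde g.$$

We claim that $\pi(\tilde g)=w_{\tau_1^0}\otimes\dots\otimes w_{\tau^0_d}$. At a step with label $i$, induction shows that $\pi(v)$ involves only the $w_l$ with $l\ge i$. Each $u_j$ is a combination of nonempty products of elements $e_{ab}$ with $b<a\le i$, and these kill $\pi(v)$. Since $\pi$ commutes with $\mathfrak n^-$, we get $\pi(v')=\pi(v)\otimes w_i$. This proves the claim.

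By (7), $\tilde g$ lies in $\Sigma_A(\mu)$ and generates it under $A$ and the $s_k$. Also $s_k\tilde g=\pm\tilde g$ when $\tau_k^0=\tau^0_{k+1}$.

Consider (8) for a step of colour $c$. The numerator $\theta_i-\theta_j$ is a unit of $A$ unless $\eta_c(\nu,j)=1$. The denominator is a unit unless $\eta_c(\nu,j)=-1$. In each exceptional case the factor equals $t_i-t_j$. Hence
$$(\tilde g,\tilde g)\in A^\times\gamma.\tag{10}$$

*Step 2: identifying the module.* The vectors $v_0\otimes w_i$ generate $Z_A\otimes V$. By Lemma 4.3, the product $\prod_j(x_1-\chi_j(\kappa)-t_j)$ therefore kills $N_A$. So (BK) applies to each $N_A/\mathfrak m^sN_A$. Passing to the limit, $R$ acts on $N_A$ and commutes with $\mathfrak g$. The operators $1_{\mathbf c}$ and $y_k$ are limits of polynomials in $x_1,\dots,x_d$, so they are self-adjoint.

The vector $\tilde g$ satisfies the first two relations in (3). If $\tau^0_k=\tau^0_{k+1}$, then $A\tilde g$ is stable under $s_k$ and all the $y_l$, and hence under $\psi_k$. But $\psi_k$ changes the word, so $\psi_k\tilde g=0$.

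We thus get a homomorphism $M(\mu)\otimes_SA\to\Sigma_A(\mu)$ sending $g$ to $\tilde g$. It is surjective by Step 1, (BK) and Nakayama's lemma. Both modules are free of the same rank, so it is an isomorphism. We identify them.

*Step 3: comparing the forms.* The $g_\tau$ have distinct joint eigenvalues for the self-adjoint operators $y_k$. They are therefore orthogonal for $(\,,)$. By (10), the functional $(g,-)$ is a unit multiple of $\phi$.

It follows that, modulo $p$, the values of $\phi$ on $M(\mu)$ lie in
$$A\cap(S'\otimes\mathbb F_p)=\mathbb F_p[t_1,\dots,t_r].$$
This proves the first assertion of the proposition.

Now reduce modulo $\mathfrak m$. The radical of $(\,,)$ is $\{v:\phi(H_dv)=0\}$, because $g$ generates the module and the image of $H_d$ is closed under adjoints. The right radical of $\langle\,,\rangle$ is $\{v:\phi(Rv)=0\}$. By (BK), the two radicals coincide. Different word spaces are orthogonal for both forms. So $(\,,)$ has rank $\operatorname{rk}_p(\mathbf c,\mu)$ on $1_{\mathbf c}N_\mu^{\mathfrak n^+}$.

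By Lemma 4.1(a), this rank is the multiplicity of $Q(\mu)$ in the projective module $1_{\mathbf c}N$. On the other hand, the coefficient of $v_\mu$ in $[1_{\mathbf c}N]$ is $\dim1_{\mathbf c}N_\mu^{\mathfrak n^+}$. By Step 2, this is the number of paths to $\mu$ with word $\mathbf c$. By (1), we conclude that $[1_{\mathbf c}N]=F_{\mathbf c}v_\kappa|_{q=1}$. ∎

## 5. Finiteness, uniformly in $p$

A *stretch* of a path is a sequence of at most $p-1$ consecutive steps with the same label. Its word is a run.

**Lemma 5.1.** *A $K$-word is the word of at most $2^{rK}$ paths. Each such path $\tau$ splits into at most $rK$ stretches, and $|\deg_{ij}\tau|\le rK$ for all $i\ne j$.*

*Proof.* Consider one run of the word. Suppose that a particle moves at step $k$ and has moved earlier in this run. The colour of its previous step is adjacent to $c_k$. Since the run has length at most $p-1$, its only earlier letter adjacent to $c_k$ is $c_{k-1}$. So the steps of each particle within the run are consecutive. This gives at most $r$ stretches per run.

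Fix the weight $\nu$ at the start of the run. If particle $i$ moves, it must start at the unique occurrence of the colour $\chi_i(\nu)$. So the set of particles that move determines the path along the run. This gives at most $2^r$ choices per run.

Finally, a stationary particle has sign $+1$ for exactly one colour and sign $-1$ for exactly one colour. So each stretch contributes $-1$, $0$ or $1$ to $\deg_{ij}\tau$. ∎

We now choose the reduced expressions that define $\psi_\tau$. Split $\tau$ into the least possible number $L$ of stretches. The permutation $w_\tau$ permutes $L$ corresponding blocks of $\tau^0$. Take a reduced expression for this permutation of blocks, and expand each of its factors. Then $\psi_\tau$ is a product of at most $\binom L2$ *exchanges*. An exchange is a product of elements $\psi_k$ that moves one run past an adjacent run, crossing each strand of the first with each strand of the second exactly once.

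A *signed monomial* is an element $\pm\prod_{j<i}(t_i-t_j)^{n_{ij}}$ of $S'$, with $n_{ij}\in\mathbb Z$.

**Lemma 5.2.** *Consider an exchange of two adjacent runs $J,J'$ among the runs of an $L$-word. Each of its matrix entries in the basis $(g_\tau)$ is zero or a signed monomial. The exponents are bounded in terms of $r$ and $L$ only.*

*Proof.* Expand the coefficient of $g_{\tau'}$ in the image of $g_\tau$ using Lemma 3.1. Each strand has a fixed colour and carries a label. In a nonzero term, the two labels at each crossing are distinct. If the colours differ, both strands keep their labels. If the colours agree, the strands either keep or swap their labels, according to the two terms of (4).

Each colour occurs at most once in $J$ and at most once in $J'$. So there is at most one crossing of two strands of that colour, and $\tau,\tau'$ determine the choice made there. Hence there is at most one nonzero term, and it is a signed monomial.

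Consider a crossing with colours $c,c'$ and labels $\{i,j\}$ that takes a path $\upsilon$ to a path $\upsilon'$. By (2) and (4), it contributes $\pm(t_i-t_j)^e$, where in every case
$$2e=\deg_{ij}\upsilon-\deg_{ij}\upsilon'-c\cdot c'.$$
It does not change the degree for any other pair of labels. Summing over all crossings gives
$$2n_{ij}=\deg_{ij}\tau-\deg_{ij}\tau'-\sum_{\text{crossings with labels }\{i,j\}}c\cdot c'.\tag{11}$$
Both $\tau$ and $\tau'$ have $L$-words, so Lemma 5.1 bounds the first two terms.

To bound the sum, cut the circle of colours at the ends of all stretches of $\tau$ within $J$ and $J'$. By Lemma 5.1, this gives boundedly many arcs. It cuts $J$ and $J'$ into pieces, each of which lies over one arc and has a constant initial label. Consider a piece of $J$ and a piece of $J'$.

* If they lie over different arcs, at most two of their mutual crossings have $c\cdot c'\neq0$. Each of these has $c\cdot c'=-1$.
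* If they lie over the same arc $I$, their strands swap labels only with one another. So all their mutual crossings carry the same pair of labels. The contribution to the sum for that pair is $\sum_{c,c'\in I}c\cdot c'=2$, because $I$ is a proper arc.

Thus each pair of pieces contributes at most $2$ in absolute value to the sum in (11). This bounds $n_{ij}$. ∎

**Proposition 5.3.** *For each $r$ and $K$ there is an effectively computable finite set $\mathcal G(r,K)$ of matrices over $S'$ with the following property. For every odd prime $p$, every $K$-word $\mathbf c$ and every $\mu$, we have $\Gamma(\mathbf c,\mu)\in\mathcal G(r,K)$.*

*Proof.* The matrix has size at most $2^{rK}$. Put $L=rK$. An entry of the matrix is $\gamma$ times the coefficient of $g_{\tau^0}$ in $\psi_\tau^*\psi_{\tau'}g_{\tau^0}$.

The operator $\psi_\tau^*\psi_{\tau'}$ is a product of at most $L^2$ exchanges. All the intermediate words, including $\mathbf c^0$, are $L$-words. By Lemma 5.1, their word spaces have rank at most $2^{rL}$, and the exponents of $\gamma$ are bounded.

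By Lemma 5.2, the entry is thus a sum of boundedly many signed monomials with bounded exponents. All these bounds are computable from $r$ and $K$. Let $\mathcal G(r,K)$ be the set of all matrices that satisfy them. ∎

## 6. Proofs of the main results

### The choice of $p_0$

Take $K$ as in Lemma 2.3, and increase it so that $K\ge r+2C$. Then every word $\mathbf c^0$ of length at most $Cp$ is a $K$-word.

Choose $p_0\ge2$ so that the following hold for all primes $p>p_0$ and all $\Gamma\in\mathcal G(r,K)$.

1. If $\Gamma$ has polynomial entries modulo $p$, then it has entries in $S$.
2. If $\Gamma$ has entries in $S$, then $\Gamma|_{t=0}$ has the same rank over $\mathbb Q$ and over $\mathbb F_p$.

To arrange the first condition, write an entry outside $S$ as $f/\prod(t_i-t_j)^{n_{ij}}$ in lowest terms. Some factor $t_i-t_j$ of the denominator then satisfies $f|_{t_i=t_j}\ne0$, and this remains true modulo all large primes. To arrange the second, take $p_0$ larger than the absolute values of all the minors. Since $\mathcal G(r,K)$ is finite and computable, so is $p_0$.

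### Proof of Theorem A

Let $p>p_0$ and $\lambda\in X$. We must show that $[Q(\lambda)]=B_\lambda|_{q=1}$.

Shifting the $X$-grading by $p\nu$ is an autoequivalence of $\mathcal C$, so $[Q(\lambda+p\nu)]=z^\nu[Q(\lambda)]$. By Lemma 2.2 we may therefore assume that
$$B_\lambda=bv_\kappa,\qquad b\in\mathbf B_d,\quad d\le Cp.$$
Below, $\mu$ runs over the endpoints of the paths of length $d$.

*Step 1: modules in characteristic zero.* By Propositions 4.2 and 5.3 and condition 1, the matrix $\Gamma(\mathbf c^0,\mu)$ has entries in $S$. By (5), the pairing on $M(\mu)$ is $S$-valued.

Specialize at $t=0$ to obtain the graded $R\otimes\mathbb Q$-module $\bar M(\mu)=M(\mu)\otimes_S\mathbb Q$. The pairing gives a homomorphism of degree zero from $\bar M(\mu)$ to its graded dual. Let $D(\mu)$ be its image. Then $\dim1_{\mathbf c}D(\mu)$ is the rank of $\Gamma(\mathbf c,\mu)|_{t=0}$ over $\mathbb Q$. By condition 2,
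$$\dim1_{\mathbf c}D(\mu)=\operatorname{rk}_p(\mathbf c,\mu)\qquad\text{for every }K\text{-word }\mathbf c\text{ of length }d.\tag{12}$$

By (1), $\dim_q1_{\mathbf c}\bar M(\mu)$ is the coefficient of $v_\mu$ in $F_{\mathbf c}v_\kappa$. The $F_{\mathbf c}$ span the degree $d$ part of $U_q^-$. So (VV) gives the graded composition multiplicities
$$[\bar M(\mu):L_{b'}]_q=\text{the coefficient of }v_\mu\text{ in }b'v_\kappa\qquad(b'\in\mathbf B_d).\tag{13}$$

*Step 2: expanding $B_\lambda$ in projectives.* Define a linear form $f_\mu$ on $U(\mathfrak f)_d$ by
$$f_\mu(b')=[D(\mu):L_{b'}]\qquad(b'\in\mathbf B_d),$$
where all grading shifts are counted. By (VV), $f_\mu(F_{\mathbf c})=\dim1_{\mathbf c}D(\mu)$.

If $b'v_\kappa=0$, then (13) shows that $L_{b'}$ does not occur in $\bar M(\mu)$. Hence $f_\mu(b')=0$. By Lemma 2.1, the value $f_\mu(h)$ therefore depends only on $hv_\kappa\in\mathbb T_1$.

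By Lemma 2.3, we can write $bv_\kappa=\sum n_{\mathbf c}F_{\mathbf c}v_\kappa$ in $\mathbb T_1$, where $n_{\mathbf c}\in\mathbb Q$ and each $\mathbf c$ is a $K$-word. Proposition 4.2 and (12) now give
$$B_\lambda|_{q=1}=\sum_\mu\sum_{\mathbf c}n_{\mathbf c}\,f_\mu(F_{\mathbf c})\,[Q(\mu)]=\sum_\mu f_\mu(b)\,[Q(\mu)].\tag{14}$$

*Step 3: the grading.* By (13),
$$[\bar M(\mu):L_b]_q=d_{\mu\lambda}(q)\in\delta_{\mu\lambda}+q\,\mathbb Q[q].$$
Since $L_b$ is self-dual, its graded multiplicity in the dual of $\bar M(\mu)$ is $d_{\mu\lambda}(q^{-1})$. The module $D(\mu)$ is a graded quotient of $\bar M(\mu)$ and a graded submodule of its dual. So only an unshifted copy of $L_b$ can occur in $D(\mu)$.

It follows that $f_\mu(b)=0$ for $\mu\ne\lambda$, and that $f_\lambda(b)\in\{0,1\}$. The left side of (14) is nonzero by Lemma 2.1. Hence $f_\lambda(b)=1$ and $B_\lambda|_{q=1}=[Q(\lambda)]$. ∎

Equation (13) also shows that $d_{\mu\lambda}(q)$ has nonnegative integer coefficients.

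### Proof of Corollary B

By Lemma 4.1, the rule $P(\lambda)=Q(\hat\lambda)$ defines a bijection $\lambda\mapsto\hat\lambda$ of $X$. By (6) and Theorem A,
$$[Z(\mu):L(\lambda)]=d_{\mu\hat\lambda}(1).$$
The left side is $1$ for $\mu=\lambda$ and vanishes unless $\mu\ge\lambda$. This gives the stated description of $\hat\lambda$.

Intervals in $X$ are finite, so the matrix is invertible. Its inverse expresses $\operatorname{ch}L(\lambda)$ in terms of the $\operatorname{ch}Z(\mu)$ with $\mu\le\lambda$. Only finitely many terms contribute to each weight space.

Finally, write a dominant weight as $\lambda=\lambda^0+p\lambda^1$, where $\lambda^1$ is dominant and $0\le\lambda^0_i-\lambda^0_{i+1}<p$ for $i\neq m$. By [Ku2], the simple $G$-supermodule $L_G(\lambda^0)$ restricts to $L(\lambda^0)$, and
$$L_G(\lambda)\cong L_G(\lambda^0)\otimes L_{GL_m\times GL_n}(\lambda^1)^{[1]},$$
where $[1]$ denotes the Frobenius twist. The character of the second factor is given by the purely even cases of the corollary and Steinberg's tensor product theorem. ∎
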